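\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,framed}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\poly}{\mathrm{poly}}

\title{Linear-Oracle Optimization over Polytopes\\ in Polynomial Time and Almost Linear Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study convex minimization over a polytope in $\R^n$ that is accessible only through a linear
oracle. The away-step conditional gradient method solves this problem at a linear rate, but it
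stores an active set of order $n^2$ numbers, and its rate depends on constants that can be
exponentially bad. Cutting-plane methods avoid these constants and also store order $n^2$ numbers.
We show that both costs can be removed together. For every fixed $\gamma>0$ we give a randomized
method that runs in polynomial time and uses $O((n\ell)^{1+\gamma})$ bits, where $\ell$ is the
number of bits in one coordinate of a vertex and in the required accuracy. The same bounds hold for
linear programming with a separation oracle and an interior point, for piecewise linear convex
functions with integer data, and for submodular minimization. The method recomputes its
preconditioner from the oracle whenever it is needed. This is possible because, at the minimizer of
a randomly tilted sum of shifted copies of a support function, $n$ of the copies expose edges that
form a well-conditioned basis.
\end{abstract}

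\section{Introduction}
This paper is concerned with the problem
\begin{equation}\label{P}\tag{P}
\min_{x\in X}\ \{f(x)\equiv g(Ex)+\ip{b}{x}\},
\end{equation}
in which $g:\R^r\to\R$ is smooth and strongly convex, $E$ is an $r\times n$ matrix, and
$X\subseteq\R^n$ is a polytope. We learn about $X$ only from a \emph{linear oracle}, which receives
a linear function and returns a vertex minimizing it.

The conditional gradient method \cite{FW} solves \eqref{P} while storing a few vectors, but needs
order $1/\epsilon$ oracle calls to reach accuracy $\epsilon$. Garber and Hazan \cite{GH} and
Lacoste-Julien and Jaggi \cite{LJ} proved linear convergence for variants that keep the iterate as a
convex combination of vertices. Beck and Shtern \cite{BS} proved it for the away-step method on the
full model \eqref{P}, and showed how to limit the combination to $n+1$ vertices. Their method thus
stores order $n^2$ numbers. Its rate involves a Hoffman constant and the vertex-facet distance of
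$X$, and the latter can be exponentially small even for $0/1$ polytopes \cite{RS}.
Decomposition-invariant methods \cite{GM,BZ,G26} need no active set. They require a standard-form
description of $X$ and optimization over its faces, and their rates still depend on the smallest
positive slack of a vertex. Cutting-plane methods \cite{GLS,LSW} run in polynomial time on every
rational polytope, but store an $n\times n$ matrix.

Woodworth and Srebro \cite[Question 2]{WS} asked whether convex minimization to high accuracy is
possible with nearly linear memory and polynomially many oracle calls. The lower bounds known for
subquadratic memory \cite{MSSV,BZJa,CP,MNS} are polynomial in $n$, and so do not exclude this. The
recursive cutting-plane method of \cite{BZJb} divides the quadratic memory by $p$, at the price of
$O(\frac np\log\frac1\epsilon)^p$ calls. For the related problem of \emph{finding} a point in a set
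that contains an $\epsilon$-ball, given a separation oracle, the answer is negative. Blanchard
\cite{Bl} proved that for $\gamma\le1/4$ and $e^{-n^{o(1)}}\le\epsilon\le n^{-1/2}$, a randomized
method with fewer than $n^{1+\gamma}$ bits needs $n^{-2\gamma}\epsilon^{-2(1-4\gamma)+o(1)}$ calls.

\medskip\noindent{\bf Contribution.} Let $\ell$ bound the bit length of each number in the data, as
well as $\log n$ and $\log(1/\epsilon)$, and fix $\gamma>0$.
\begin{itemize}
\item[(a)] For $r=O(n)$ we solve \eqref{P}, over any polytope with integer vertices, in
$O((n\ell)^{1+\gamma})$ bits and time $\kappa(n\ell)^{O(1/\gamma)}$, where $\kappa$ is the condition
number of $g$ (Theorem~\ref{thm:P}). No Hoffman constant and no geometric constant of $X$ appears.
Holding a single iterate already takes $n\ell$ bits.
\item[(b)] We solve linear programs given by a separation oracle and an interior point in polynomial
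time and the same memory (Theorem~\ref{thm:LP}). The number of constraints may be exponential. Up to
the factor $(n\ell)^\gamma$ and the use of randomness, this answers the question of \cite{WS}
positively for piecewise linear functions with integer data. It also gives submodular minimization in
polynomial time and almost linear memory.
\item[(c)] Both results come from a geometric fact (Lemmas~\ref{lem:structure} and
\ref{lem:sharp}). A well-conditioned basis of $n$ edge directions of a polytope can be recovered
from its linear oracle, given only $O((n\ell)^\gamma)$ stored vectors. These vectors can themselves
be found in small memory.
\end{itemize}
These are complexity results, and the exponents are far too large for practical use. The running
time is polynomial rather than linear in $\log(1/\epsilon)$, and the output is not accompanied by a
convex decomposition. We do not settle the question of \cite{WS} for arbitrary Lipschitz convex
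functions.

Several ingredients are borrowed. The outer scheme alternates cuts with rounding by a random walk,
as in \cite{BV}. We use barycentric spanners \cite{AwK}, Nisan's generator \cite{N}, and the
log-Laplace transform of a convex body, familiar from the entropic barrier \cite{BE}. The cells in
Lemma~\ref{lem:sharp} are those of a mixed subdivision \cite{HS}. The change of variables in
Lemma~\ref{lem:structure} is of a kind used for monotone operators \cite{AA} and for objective
perturbation \cite{CMS}. The remark that queries near a point where many pieces tie reveal those
pieces again appears in \cite{Bl}.

\medskip\noindent{\bf Paper layout.} Section~\ref{sec:prelim} gives two technical lemmas, the model
of computation, and basic operations on implicitly stored preconditioners.
Section~\ref{sec:shifted} proves the geometric lemmas, Section~\ref{sec:method} states the method,
and Section~\ref{sec:analysis} analyzes it. Section~\ref{sec:examples} applies it to \eqref{P} and to
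other problems. The appendix implements the basic operations.

\medskip\noindent{\bf Notations.} We write $\norm{\cdot}$ for the Euclidean and spectral norms, $\B$
for the Euclidean unit ball, and $e_1,\dots,e_n$ for the standard basis. For a convex body $K$, the
width in direction $d$ is $w_K(d)=\max_{v\in K-K}\ip dv$. If the origin is interior to $K$, the
gauge of $K$ is $x\mapsto\min\{t\ge0:x\in tK\}$. The Jacobian matrix of a map $V$ is $DV$.

\section{Preliminaries}\label{sec:prelim}
\subsection{Mathematical Preliminaries}
The first lemma collects standard relations between a log-concave measure and its covariance.

\begin{lemma}\label{lem:logconcave}
Let $U$ be a continuous convex function with minimum $0$ on a convex body $C\subseteq\R^n$. Let $\pi$
be the probability measure on $C$ with density proportional to $e^{-U}$. Let $\bar p$ be its mean,
$\Gamma$ its covariance, and $\cE=\Gamma^{1/2}\B$. Then
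\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $U(\bar p)\le n$;
\item $p-\bar p\in2(n+1+U(p))\cE$ for every $p\in C$;
\item $\bar p+\frac1{10}\cE\subseteq\{p\in C:U(p)\le5n\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put a minimizer at the origin. By convexity,
$t^n\int_Ce^{-tU}=\int_{tC}e^{-tU(p/t)}dp$ is nondecreasing in $t$. Differentiating at $t=1$ gives
$\mathbb E_\pi U\le n$, and (i) follows from Jensen's inequality.

For (ii), let $\theta=1/(n+1+U(p))$ and $q\sim\pi$. The law of $q'=(1-\theta)q+\theta p$ has density
at most $(1-\theta)^{-n}e^{\theta U(p)}\le e$ with respect to $\pi$. Hence, for every $a$,
$$\theta^2\ip a{p-\bar p}^2\le\mathbb E\ip a{q'-\bar p}^2\le e\,a^T\Gamma a .$$

For (iii), the convex set $\{U\le5n\}$ has measure at least $4/5$. A log-concave random variable of
variance one has density at most $1$, and exceeds its mean with probability at least $1/e$
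\cite[Section 5]{LV}. So every halfspace that meets $\bar p+\frac1{10}\cE$ has measure at least
$1/e-1/10>1/5$, and therefore meets $\{U\le5n\}$.
\end{proof}

\begin{lemma}\label{lem:volume}
Let $\rho\ge1$, let $\Omega\subseteq\rho\B$ be open, and let $V$ be a $C^1$ vector field on $\Omega$
such that $\norm V\le1/\rho$ and $\omega\mapsto\omega+V(\omega)$ is injective. Then a standard
Gaussian $\omega$ satisfies $\mathbb E\big[1_\Omega\,|\det(I+DV(\omega))|\big]\le5$.
\end{lemma}
\begin{proof}
The Gaussian density at $\omega$ is at most $e^{3/2}<5$ times the density at $\omega+V(\omega)$. The
claim follows by a change of variables.
\end{proof}

\subsection{The Model and the Underlying Linear Program}
Our algorithms are randomized Turing machines with read-only input. Memory means work space in bits,
including the current query and its answer. Random bits cannot be read twice. Oracles are
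deterministic, so a repeated query receives the same answer. We will reduce \eqref{P} to the problem
\begin{equation}\label{LP}\tag{LP}
\min\{\ip cx:x\in P\},\qquad P=\{x\in\R^n:\ip ax\le\beta\ \text{ for all }(a,\beta)\in\mathcal A\}.
\end{equation}
\begin{assumption}\label{ass}
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $P\subseteq[-2^\ell,2^\ell]^n$ for a given integer $\ell\ge\log_2n$.
\item The entries of $c$ and of every $(a,\beta)\in\mathcal A$ are integers of absolute value at
most $2^\ell$, and $\beta\ge1$.
\item An oracle, given $x$, either confirms $x\in P$ or returns a violated $(a,\beta)\in\mathcal A$.
\end{enumerate}
\end{assumption}

We fix $\gamma\in(0,\frac12]$ and put $\nu=n\ell$. By adding dummy variables we may assume that $n$
exceeds a constant depending on $\gamma$. The symbol $\poly$ stands for a quantity at most
$\nu^{C/\gamma}$ with $C$ absolute. Constants in $O(\cdot)$ may depend on $\gamma$, except in the
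exponent $O(1/\gamma)$. In particular $\poly\le2^{O(\ell)}$.

A number is \emph{short} if it is a dyadic rational with $O(\ell)$ bits. A matrix or list with
$\poly$ short entries is \emph{implicit} if each entry can be recomputed from the stored data in time
$\poly$, possibly with oracle calls. Implicit objects may be defined in terms of other implicit
objects. Each such step multiplies the running time by $\poly$, so the depth of these definitions
must remain bounded. This is the main difficulty.

\subsection{Frames}
We call a convex body \emph{admissible} if it lies in $2^{O(\ell)}\B$, contains a ball of radius
$2^{-O(\ell)}$, and membership in it can be tested in time $\poly$, up to any prescribed distance
$2^{-O(\ell)}$.

\begin{defin}[Frame and rounding]
Let $K$ be admissible and let $z$ be a short vector. A {\bf frame of quality $Q$} for $K$ is a pair
$(z,R)$, with $R$ an implicit nonsingular $n\times n$ matrix, such that
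$$z+Q^{-1}R^{-1}\B\subseteq K\subseteq z+QR^{-1}\B .$$
A {\bf rounding} of $K$ is a pair $(z,S)$, with $S$ an implicit matrix with $n$ rows, such that
$z+S\B\subseteq K\subseteq z+n^3S\B$.
\end{defin}

\begin{defin}[Norming list]
A list $\cD$ of vectors is {\bf $\mu$-norming} for $K$ if every $v$ that satisfies
$|\ip dv|\le w_K(d)$ for all $d\in\cD$ lies in $\mu(K-K)$.
\end{defin}
The last property is unaffected by rescaling the members of $\cD$. The following two lemmas combine
known techniques and are proved in the appendix. Both procedures take time $\poly$ and
$O(\nu\log\nu)$ additional bits.

\begin{lemma}[Rounding]\label{lem:round}
From a frame of quality $\poly$ for an admissible body $K$ one can compute a rounding of $K$, with
any prescribed failure probability $1/\poly$. The matrix $S$ is defined in terms of the given frame.
The bit length of $z$ depends only on $n$ and on the inner and outer radii of $K$.
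\end{lemma}

\begin{lemma}[Selection]\label{lem:select}
Let $(z,S)$ be a rounding of $K$, let $\cD$ be an implicit list, and let $1\le\mu\le\poly$. There is
a deterministic procedure that either reports failure, or returns $n$ members of $\cD$, scaled by
powers of two, that are the rows of a frame $(z,R)$ of quality $\mu n^5$. It does not fail if $\cD$
is $\mu$-norming for $K$.
\end{lemma}

A selected frame is stored as $n$ indices and $n$ exponents. It refers to $\cD$ but not to $S$. The
next lemma shows how a frame is used to make progress.

\begin{lemma}[Descent step]\label{lem:descent}
Let $h$ be a convex function on a convex domain, with minimum $h^*$. Let $(z,R)$ be a frame of
quality $Q$ for $\{h\le\tau\}$, and put $\Delta=\tau-h^*$ and $a=\tau-h(z)$. Then
$\Delta/(2Q^2)\le a\le\Delta$. If $\tau-a/2\le\tau'\le\tau-a/4$, then $(z,R)$ is a frame of quality
$2Q$ for $\{h\le\tau'\}$, and
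$$\Delta/2\le\tau'-h^*\le(1-1/(8Q^2))\Delta .$$
\end{lemma}
\begin{proof}
If $x^*$ is a minimizer, then $z-Q^{-2}(x^*-z)\in\{h\le\tau\}$. Convexity gives
$h(z)\le\tau-\Delta/(Q^2+1)$, and the numerical bounds follow. Moreover, the midpoint of $z$ and any
point of $\{h\le\tau\}$ has value at most $\tau-a/2\le\tau'$.
\end{proof}

By \emph{descending to accuracy $\epsilon$} we mean alternating this step with a replacement of the
frame by one of quality $Q$, until $a$, computed up to a factor of two, is at most $\epsilon/(4Q^2)$.
The final gap $\Delta$ is then at most $\epsilon$. If the first gap lies between $1$ and
$2^{O(\ell)}$ and $\epsilon=2^{-O(\ell)}$, there are $O(Q^2\ell)$ steps, all gaps are at least
$\epsilon/(16Q^2)$, and all levels $\tau$ can be taken short.

\section{The Frame Replacement Method}
Lemma~\ref{lem:round} restores the quality of a frame, but its output refers to the old frame. To
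iterate we need a norming list that refers only to the oracle and to a few stored vectors. We obtain
one from the minimizer of an auxiliary function.

\subsection{Sums of Shifted Gauges}\label{sec:shifted}
Let $K$ be an admissible polytope defined by inequalities $\ip ax\le\beta$ with short data, and let
$(z,S)$ be a rounding of $K$. The gauge of $K-z$ is
$$\varphi(x)=\max_{p\in W}\ip px,\qquad
W=\operatorname{conv}\Big\{\frac a{\beta-\ip az}\Big\}.$$
In the analysis we use \emph{normalized coordinates}, in which points are multiplied by
$(SS^T)^{-1/2}$ and linear forms by $(SS^T)^{1/2}$. This changes lengths by a factor of at most
$2^{O(\ell)}$. In these coordinates $n^{-3}\B\subseteq W\subseteq\B$, and distinct vertices of $W$
are at distance at least $2^{-O(\ell)}$. Put
$$k=\lceil\nu^\gamma\rceil,\qquad m=\lceil14/\gamma\rceil,\qquad N=k^m\in[\nu^{14},\nu^{16}],\qquad
\Lambda=\nu^{35m}.$$
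Draw independent standard Gaussian vectors $\xi$ and $u_i$, for
$i\in\{1,\dots,m\}\times\{1,\dots,k\}$. For $j\in\{1,\dots,k\}^m$ let
$s_j=u_{(1,j_1)}+\dots+u_{(m,j_m)}$, and write $j\sim i$ if $u_i$ occurs in this sum. Thus $mk$
vectors determine $N$ shifts. The auxiliary function is
\begin{equation}\label{eq:h}
h(x)=\frac1N\sum_j\varphi(x+s_j)-\ip yx,\qquad y=n^{-4}\xi .
\end{equation}
Let $\Omega$ be the event that $\norm\xi<n/2$ and $\norm{u_i}<\nu$ for all $i$. By Markov's
inequality it has probability $1-O(n^{-1/2})$. On $\Omega$, the point $y$ is interior to $W$ and
\begin{equation}\label{eq:growth}
\frac{\norm x}{2n^3}-m\nu\le h(x)\le2\norm x+m\nu .
\end{equation}

We describe the level sets of $h$ by a smoothing, which is used only in the analysis. For
$0<\delta\le m\nu$ let
$$\varphi_\delta(x)=\delta\log\int_We^{\ip px/\delta}dp,\qquad
\Phi(x,u)=\frac1N\sum_j\varphi_\delta(x+s_j).$$
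The function $\Phi$ is smooth and jointly convex, and its Hessian in $x$ is positive definite. On
$\Omega$, the function $\Phi(\cdot,u)-\ip y\cdot$ has a unique minimizer $\bar x$, which depends
smoothly on $(\xi,u)$. Apply Lemma~\ref{lem:logconcave} on $W$ to
$$U_j(p)=\big(\varphi(\bar x+s_j)-\ip p{\bar x+s_j}\big)/\delta,$$
and denote the resulting objects by $\bar p_j$, $\Gamma_j$ and $\cE_j$. Let
$\norm v_j=\max_{d\in\cE_j}\ip dv$. The gradient and Hessian of $\varphi_\delta$ at $\bar x+s_j$ are
$\bar p_j$ and $\Gamma_j/\delta$. In particular $\frac1N\sum_j\bar p_j=y$. For $p\in W$ define the
affine function
\begin{equation}\label{eq:lambda}
\lambda_{j,p}(x)=\ip{p-\bar p_j}{x+s_j}=\delta\big(U_j(\bar p_j)-U_j(p)\big)+\ip{p-\bar p_j}{x-\bar x},
\end{equation}
and let $D_j=\max_{p\in W}\lambda_{j,p}\ge0$.

\begin{lemma}\label{lem:level}
On $\Omega$ the following hold, with $h^*=\min h$.
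\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $h(\bar x)\le h^*+n\delta$ and $\norm{\bar x}\le\nu^6$.
\item If $\max_j\norm v_j\le\delta/2$, then $h(\bar x+v)\le h^*+3n\delta$.
\item If $h(x)\le h^*+6n\delta$, then $D_j(x)\le7nN\delta$ and $\norm{x-\bar x}_j\le120nN\delta$ for
all $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $h=h_0+\frac1N\sum_jD_j$ for a constant $h_0$, and
$D_j(\bar x)=\delta U_j(\bar p_j)\le n\delta$. Hence $h_0\le h^*\le h(\bar x)\le h_0+n\delta$.
Together with \eqref{eq:growth} this gives (i). If $\norm v_j\le\delta/2$, then \eqref{eq:lambda} and
Lemma~\ref{lem:logconcave}(ii) give
$$\lambda_{j,p}(\bar x+v)\le\delta(n-U_j(p))+\delta(n+1+U_j(p))\le3n\delta,$$
which proves (ii). In (iii) we have $\frac1N\sum_jD_j(x)\le7n\delta$, while
Lemma~\ref{lem:logconcave}(iii) gives $D_j(x)\ge\frac1{10}\norm{x-\bar x}_j-5n\delta$.
\end{proof}

The next lemma is the core of the paper. It says that, up to errors of order $\sqrt\delta$, every
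$\cE_j$ is a segment, and these segments are robustly linearly independent. The constant $\Lambda$
depends neither on $\delta$ nor on $K$.

\begin{lemma}\label{lem:structure}
Fix $0<\delta\le m\nu$. On $\Omega$, except for an event of probability at most $2\nu^{-2}$, the
following hold.
\begin{enumerate}[label=(\Alph*),itemsep=0pt]
\item $\frac1N\sum_j\norm v_j^2\ge\delta\norm v^2/\Lambda$ for every $v$.
\item If $d_j\in\cE_j$ for all $j$, then
$\max_j\norm{d_j}\le\Lambda\big(\norm{\sum_jd_j}+\sqrt\delta\big)$.
\item The second largest semi-axis of every $\cE_j$ is at most $\Lambda\sqrt\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define
$$F_j=\frac{\Gamma_j}{N\delta},\quad H=\sum_jF_j,\quad H_i=\sum_{j\sim i}F_j,\quad
M_i=H^{-1}H_i,\quad P_i=H_i-H_iH^{-1}H_i .$$
We first bound these matrices. Let $A_i=\nabla_{u_i}\Phi(\bar x,u)=\frac1N\sum_{j\sim i}\bar p_j$,
and consider the map $T(\xi,u)=(n^{-4}\bar x,(A_i)_i)$ on $\Omega\subseteq\nu^2\B$. Since
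$(y,(A_i)_i)$ is the gradient of the convex function $\Phi$ at $(\bar x,u)$, any two points of
$\Omega$ satisfy
$$\ip{y-y'}{\bar x-\bar x'}+\sum_i\ip{u_i-u_i'}{A_i-A_i'}\ge0 .$$
That is, $T$ is monotone. Also $\norm T\le\nu^6$. So Lemma~\ref{lem:volume} applies to
$V=\nu^{-8}T$. Monotonicity gives $\norm{(I+DV)w}^2\ge\norm w^2+\norm{DVw}^2$ for all $w$. Hence all
singular values of $I+DV$ are at least one, and $|\det(I+DV)|\ge\norm{DV}$. By Markov's inequality,
$\norm{DT}\le5\nu^{10}$ except with probability $\nu^{-2}$. Differentiating
$\nabla_x\Phi(\bar x,u)=y$ gives
$$\frac{\partial\bar x}{\partial y}=H^{-1},\qquad\frac{\partial\bar x}{\partial u_i}=-M_i,\qquad
\frac{\partial A_i}{\partial u_i}=P_i .$$
Thus $n^{-8}H^{-1}$, $-n^{-4}M_i$ and $P_i$ are blocks of $DT$, and
\begin{equation}\label{eq:blocks}
\norm{H^{-1}},\ \norm{M_i},\ \norm{P_i}\le\nu^{19}\qquad\text{for all }i.
\end{equation}
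The first of these bounds implies (A).

For (B), fix $i$. Let $B_j=I-M_i$ if $j\sim i$, and $B_j=-M_i$ otherwise. Expanding the products
shows that $\sum_jB_j^TF_jB_j=P_i$. Therefore
$\norm{B_j^T\Gamma_j^{1/2}}^2\le N\delta\norm{P_i}$. For $d_j\in\cE_j$ we have
$$\sum_{j\sim i}d_j=M_i^T\sum_jd_j+\sum_jB_j^Td_j .$$
By \eqref{eq:blocks} and $N\le\nu^{16}$, it follows that
\begin{equation}\label{eq:split}
\Big\|\sum_{j\sim i}d_j\Big\|+\sqrt\delta\le\nu^{35}\Big(\Big\|\sum_jd_j\Big\|+\sqrt\delta\Big).
\end{equation}
Replacing $d_j$ by $0$ for $j\not\sim i$ preserves the condition $d_j\in\cE_j$. We may thus apply
\eqref{eq:split} successively with $i=(1,j_1),\dots,(m,j_m)$. After these $m$ steps only the term
with index $j=(j_1,\dots,j_m)$ remains, and (B) follows.

For (C), fix $j$ and $u$, and apply Lemma~\ref{lem:volume} to $V(\xi)=\bar p_j/n$ with $\rho=n$. The
map $\xi\mapsto\xi+V(\xi)$ is injective, because $y+n^{-5}\bar p_j$ is the gradient at $\bar x$ of
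the strictly convex function $\Phi(\cdot,u)+n^{-5}\varphi_\delta(\cdot+s_j)$, and $\bar x$ determines
$y$. We have $DV=n^{-5}NF_jH^{-1}$, and the eigenvalues of $F_jH^{-1}$ lie in $[0,1]$. If two of them
exceed $1/2$, then $\det(I+DV)\ge n^{-10}N^2/4$. This has probability at most $20n^{10}/N^2$. Summing
over $j$ gives at most $20n^{10}/N\le\nu^{-2}$.

Suppose then that $F_jH^{-1}$ has at most one eigenvalue above $1/2$, and let
$\Gamma'=\sum_{j'\ne j}\Gamma_{j'}$. Diagonalizing $\Gamma_j$ and $\Gamma'$ simultaneously, we find a
hyperplane through the origin on which $d^T(\Gamma')^{-1}d\le d^T\Gamma_j^{-1}d$. Every $d\in\cE_j$
in this hyperplane satisfies
$$-d\in(\Gamma')^{1/2}\B\subseteq\sum_{j'\ne j}\cE_{j'} .$$
Applying (B) to a family with sum zero gives $\norm d\le\Lambda\sqrt\delta$. The hyperplane contains
a line in the plane of the two longest axes of $\cE_j$, so (C) follows.
\end{proof}

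So far $W$ could have been any convex body between the two balls. We now use its rational vertices.

\begin{lemma}\label{lem:sharp}
There is $\zeta=2^{-O(\ell)}$ such that on $\Omega$, except for an event of probability $O(1/\nu)$,
the following holds for all $0<\delta\le m\nu$.
\begin{enumerate}[label=(\Alph*),start=4]
\item $\max_j\norm v_j\ge\zeta\norm v$ for every $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
For fixed $u$, the subdifferentials of $\frac1N\sum_j\varphi(\cdot+s_j)$ are finitely many polytopes,
and they cover the interior of $W$. Call the full-dimensional ones \emph{cells}. If $y$ is interior
to a cell, then $h$ has a unique minimizer $x^*$ and grows at least linearly away from it. In
particular, cells have disjoint interiors. Almost surely on $\Omega$, the point $y$ is interior to a
cell. This cell is $\frac1N\sum_jW_j$, where $W_j$ is the face of $W$ exposed by $x^*+s_j$.

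Fix such $(\xi,u)$ and let $\delta\to0$. Lemma~\ref{lem:level}(i) shows that
$\norm{\bar x-x^*}/\delta$ stays bounded. Hence $U_j$ stays bounded on $W_j$, and
Lemma~\ref{lem:logconcave}(ii) gives $t(W_j-W_j)\subseteq\cE_j$ for some $t>0$ independent of
$\delta$. By Fatou's lemma, except with probability $2\nu^{-2}$, properties (B) and (C) hold for
infinitely many $\delta\in\{1,\frac12,\frac14,\dots\}$. In the limit, (C) shows that every $W_j$ is a
vertex or an edge. Property (B) shows that
\begin{equation}\label{eq:edges}
\max_j\norm{d_j}\le\Lambda\Big\|\sum_jd_j\Big\|\qquad\text{whenever }d_j\in\operatorname{span}(W_j-W_j).
\end{equation}
So exactly $n$ of the faces are edges, and the cell is a parallelepiped of diameter at most $2n/N$.

On any such cell the density of $y$ varies by a factor of at most $\exp(2n^9/N)\le2$. Identify the
cell affinely with $[0,1]^n$. The points outside $[\nu^{-2},1-\nu^{-2}]^n$ form at most a fraction
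$2/\nu$ of its volume. Summing over these cells, $y$ is such a point with probability at most
$4/\nu$. In the remaining case, \eqref{eq:edges} and the lower bound on the edge lengths of $W$ show
that the cell contains $y+\zeta_0\B$, where $\zeta_0=2^{-O(\ell)}$. Then
$h(x)\ge h^*+\zeta_0\norm{x-x^*}$ for all $x$. If $\max_j\norm v_j=\delta/2$, then
Lemma~\ref{lem:level}(ii), applied to $\pm v$, gives $\norm v\le3n\delta/\zeta_0$. So
$\zeta=\zeta_0/(6n)$ satisfies (D).
\end{proof}

The algorithm can store only approximations of the Gaussian vectors. This does no harm.

\begin{cor}\label{cor:finite}
Let $2^{-O(\ell)}\le\delta_0\le\Lambda^{-2}$, and replace $y$ and the $u_i$ by vectors within
distance $\delta_0^3$ of them. With probability $1-O(n^{-1/2})$, the new data lie in $\Omega$ and
satisfy (A)--(D), with constants $2\Lambda$ and $\zeta/2$, for every power of two
$\delta\in[\delta_0,m\nu]$.
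\end{cor}
\begin{proof}
Markov's inequality gives the claim about $\Omega$ as before. There are $O(\ell)$ values of $\delta$,
so we may assume that the exact data satisfy (A)--(D) for all of them. Moving the argument of
$\varphi_\delta$ by at most $\delta/4$ changes the associated density on $W$ by a factor of at most
$e^{1/2}$, and hence its covariance by a factor of at most $2$. By (A), the perturbed smooth
objective is therefore $1/(2\Lambda)$-strongly convex on $\bar x+\frac\delta8\B$. Since
$\norm{\nabla^2\varphi_\delta}\le1/\delta$, its gradient at $\bar x$ has norm at most
$\delta_0^3(1+m/\delta)<\delta/(32\Lambda)$. So its minimizer lies in that ball. Each $\Gamma_j$ thus
changes by a factor of at most $2$, and the claim follows.
\end{proof}

\subsection{The Method}\label{sec:method}
Suppose that $K$ has a separation oracle. Then for short $x\ne0$ we can compute a maximizer
$p(x)=a/(\beta-\ip az)$ of $\ip\cdot x$ over $W$. Indeed, the distinct values of $t$ at which the ray
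$z+tx$ meets the constraint hyperplanes differ by at least $2^{-O(\ell)}$. After $O(\ell)$ bisection
steps on $t$, the constraint returned at the infeasible endpoint is one that the ray meets first. We
set $p(0)=p(e_1)$.

For a short point $x$ and a set $\mathcal V$ of $n$ short directions, define the list of
\emph{chords}
$$\cD(x,\mathcal V)=\big\{\,p(x+s_j+te)-p(x+s_j):\ j\in\{1,\dots,k\}^m,\ e\in\mathcal V,\
t=\pm2^q,\ q\in\mathbb Z,\ |q|\le C_2\ell\,\big\}.$$
We clear the denominator of each chord, so that the list is implicit. The constants $C_1$ (below) and
$C_2$ are chosen in the analysis. Put $Q_*=4\Lambda n^9$.

\begin{framed}
\noindent\underline{\bf Frame Replacement (FR) Procedure}\\[2pt]
{\bf Input:} a polytope $K$ as above, with a frame $(z_0,R_0)$ of quality $3Q_*$.\\
{\bf Output:} a frame of quality $Q_*$ for $K$ that does not refer to $R_0$.
\begin{enumerate}[itemsep=1pt]
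\item Compute a rounding $(z,S)$ of $K$. Let $\mathcal V_0$ consist of the columns of $R_0^{-1}$,
rounded to short vectors.
\item Draw $u_i\sim N(0,SS^T)$ and $y\sim N(0,n^{-8}(SS^T)^{-1})$, round them to short vectors, and
store them. They define $h$ by \eqref{eq:h}.
\item Descend on $h$ to accuracy $2^{-C_1\ell}$, starting from $\tau=m\nu+2$ and the frame $(0,R_0)$.
At the start and after each descent step, replace the frame of $L=\{h\le\tau\}$ as follows: compute a
rounding $(x,S')$ of $L$, and select from the rows of $R_0$ together with $\cD(x,\mathcal V_0)$.
\item Let $x$ be the last center found in step 3. Using $(z,S)$ and $\mu=4\Lambda n^4$, select a
frame for $K$ from $\cD(x,\{e_1,\dots,e_n\})$.
\item If a selection failed, or steps 2--4 exceeded their time or memory bounds, return to step 2.
Otherwise output the frame from step 4.
\end{enumerate}
\end{framed}

The output is described by $z$, $x$, the $mk$ vectors $u_i$, the selected indices and exponents, and
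the oracle for $K$. Everything else is erased.

\begin{framed}
\noindent\underline{\bf Algorithm for \eqref{LP}}\\[2pt]
Let $K_i=P\cap[-2^i,2^i]^n$. Start with the frame $(0,4^\ell I)$ for the cube $K_{-2\ell}$.
\begin{enumerate}[itemsep=1pt]
\item For $i=-2\ell+1,\dots,\ell$, apply FR to $K_i$ with the current frame.
\item Descend on the function $\ip c\cdot$ with domain $P=K_\ell$, from $\tau=8^\ell+1$ to accuracy
$2^{-\ell}$, applying FR after each descent step.
\item Output the center of the last frame.
\end{enumerate}
\end{framed}

\subsection{Complexity Analysis}\label{sec:analysis}
Step 3 of FR is itself a minimization to high accuracy. It is easier than the original problem
because of property (C): one chord per term, together with the fixed matrix $R_0$, describes the
level sets of $h$ at every scale.

In the next three lemmas we work in the normalized coordinates of $(z,S)$, and assume the conclusion
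of Corollary~\ref{cor:finite}. We let $L=\{h\le h^*+\Delta\}$ be a level set met in step 3, $x$ the
center of a rounding of $L$, and $\delta$ the power of two with $3n\delta\le\Delta<6n\delta$. We
assume $\delta\in[\delta_0,m\nu]$; the choice of $\delta_0$ below ensures this.

\begin{lemma}\label{lem:chord}
Let $C_2$ be large enough. For every $j$ and every direction $e\in\mathcal V$ with
$2^{-O(\ell)}\le\norm e\le2^{O(\ell)}$, some multiple $d$ of a member of $\cD(x,\mathcal V)$
satisfies
$$d\in120n^4N\cE_j\qquad\text{and}\qquad|\ip de|\ge\norm e_j/40 .$$
\end{lemma}
\begin{proof}
Let $\eta=14nN\delta$, and consider the cap
$\mathcal C=\{q\in W:\ip q{x+s_j}\ge\varphi(x+s_j)-\eta\}$. We claim that
\begin{equation}\label{eq:cap}
\tfrac1{10}\cE_j\subseteq\mathcal C-\bar p_j\subseteq60n^4N\cE_j .
\end{equation}
By Lemma~\ref{lem:level}(iii), $D_j\le\eta/2$ on $L$. If $q\in\bar p_j+\frac1{10}\cE_j$, then both
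$q$ and $2\bar p_j-q$ lie in $W$. Hence $\lambda_{j,q}(x)\ge-D_j(x)\ge D_j(x)-\eta$, which means that
$q\in\mathcal C$. Conversely, let $q\in\mathcal C$, so that $\lambda_{j,q}(x)\ge-\eta$. Since
$\bar x\in L$ and $x$ is the center of a rounding, $x'=x-n^{-3}(\bar x-x)$ lies in $L$. Thus
$$\lambda_{j,q}(\bar x)=(1+n^3)\lambda_{j,q}(x)-n^3\lambda_{j,q}(x')\ge-2n^3\eta .$$
By \eqref{eq:lambda}, $U_j(q)\le n+28n^4N$. Lemma~\ref{lem:logconcave}(ii) completes the proof of
\eqref{eq:cap}.

Let $p^0=p(x+s_j)$ and $\omega=\norm e_j/10$. By \eqref{eq:cap}, after changing the sign of $e$ if
necessary, some $q\in\mathcal C$ has $\ip{q-p^0}e\ge\omega$. Let $t$ be a power of two in
$[2\eta/\omega,4\eta/\omega]$. We have $U_j\le2^{O(\ell)}$ on $W\supseteq n^{-3}\B$, so
Lemma~\ref{lem:logconcave}(ii) gives $\cE_j\supseteq2^{-O(\ell)}\B$. Hence $|\log t|=O(\ell)$, and
$t$ occurs in the list when $C_2$ is large enough.

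Let $p^1=p(x+s_j+te)$ and $\eta'=\ip{p^0-p^1}{x+s_j}\ge0$. By the optimality of $p^1$,
$$t\ip{p^1-p^0}e-\eta'\ge\ip{q-p^0}{x+s_j+te}\ge-\eta+2\eta=\eta .$$
Put $d=\frac\eta{\eta+\eta'}(p^1-p^0)$. Then $\ip de\ge\eta/t\ge\omega/4$. Both $p^0$ and $p^0+d$ lie
in $\mathcal C$, so \eqref{eq:cap} gives $d\in120n^4N\cE_j$.
\end{proof}

\begin{lemma}\label{lem:inner}
The rows of $R_0$ together with $\cD(x,\mathcal V_0)$ are $\poly$-norming for $L$. The bound does not
depend on $\Delta$ or on the earlier frames in step 3.
\end{lemma}
\begin{proof}
In normalized coordinates $\norm{R_0}$ and $\norm{R_0^{-1}}$ are at most $\poly$. Let $v$ satisfy
$|\ip dv|\le w_L(d)$ for every $d$ in the list. By (A) and Lemma~\ref{lem:level}(iii), the diameter
of $L$ is at most $\poly\cdot\sqrt\delta$. The inequalities for the rows of $R_0$ therefore give
$\norm v\le\poly\cdot\sqrt\delta$.

Fix $j$. Let $\rho$ be the largest semi-axis of $\cE_j$, and $w$ its unit direction. Some
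$e\in\mathcal V_0$ has $|\ip we|\ge\norm e/\poly$. Lemma~\ref{lem:chord} then supplies
$d\in\poly\cdot\cE_j$ with $\norm d\ge\rho/\poly$. Write $d=\alpha w+d^\perp$ with
$d^\perp\perp w$. Property (C) gives $\norm{d^\perp}\le\poly\cdot\sqrt\delta$, and so
$\rho\le\poly\cdot(|\alpha|+\sqrt\delta)$. Lemma~\ref{lem:level}(iii) gives
$w_L(d)\le\poly\cdot\delta$. Hence
$$|\alpha\ip wv|\le w_L(d)+\norm{d^\perp}\norm v\le\poly\cdot\delta .$$
Using (C) once more,
$$\norm v_j\le\rho|\ip wv|+2\Lambda\sqrt\delta\,\norm v\le\poly\cdot\delta .$$
This holds for every $j$, so Lemma~\ref{lem:level}(ii) gives $v\in\poly\cdot(L-L)$.
\end{proof}

\begin{lemma}\label{lem:final}
If $C_1$ is large enough and $\Delta\le2^{-C_1\ell}$, then $\cD(x,\{e_1,\dots,e_n\})$ is
$4\Lambda n^4$-norming for $K$. Here $e_1,\dots,e_n$ is the standard basis of the original
coordinates.
\end{lemma}
\begin{proof}
Call $j$ \emph{long} if the largest semi-axis of $\cE_j$ is at least $\zeta/4$. Take $C_1$ so large
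that $2\Lambda\sqrt\delta\le\zeta/4$. By (C), a unit vector orthogonal to the largest axes of all
long $\cE_j$ would satisfy $\max_j\norm v_j\le\zeta/4$, contradicting (D). So there is a set $J$ of
$n$ long indices.

For $j\in J$, some original basis vector $e$ has $\norm e_j\ge2^{-O(\ell)}\norm e$. By
Lemma~\ref{lem:chord}, some member of the list has a unit direction $\hat d_j$ with
$\zeta_1\hat d_j\in\cE_j$. Here $\zeta_1=2^{-O(\ell)}$ does not depend on $C_1$. Increase $C_1$ so
that $\sqrt\delta\le\zeta_1/(4\Lambda)$. For coefficients with $\max_j|\alpha_j|=1$, apply (B) to
$d_j=\zeta_1\alpha_j\hat d_j$ for $j\in J$ and $d_j=0$ otherwise. This gives
$$\Big\|\sum_{j\in J}\alpha_j\hat d_j\Big\|\ge\frac1{2\Lambda}-\frac{\sqrt\delta}{\zeta_1}\ge\frac1{4\Lambda}.$$
The square matrix with rows $\hat d_j$ therefore has least singular value at least
$1/(4\Lambda\sqrt n)$. If $|\ip{\hat d_j}v|\le w_K(\hat d_j)\le2n^3$ for all $j\in J$, then
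$\norm v\le8\Lambda n^4$. Since $K-K\supseteq2\B$, the claim follows.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:LP}
Fix $\gamma\in(0,\frac12]$. Under Assumption~\ref{ass} there is a randomized algorithm that, with
probability at least $1-2^{-\ell}$, returns $x\in P$ with $\ip cx\le\min_P\ip c\cdot+2^{-\ell}$. It
uses
$$(n\ell)^{O(1/\gamma)}\ \text{ oracle calls and bit operations}\qquad\text{and}\qquad
O\big((n\ell)^{1+\gamma}\big)\ \text{ bits of memory}.$$
Each coordinate of each query has $O(\ell)$ bits.
\end{theorem}
\begin{proof}
\emph{The outer loop.} Assumption~\ref{ass} gives $P\supseteq[-4^{-\ell},4^{-\ell}]^n$, so the first
frame has quality $\sqrt n$. Since $0\in K_i\subseteq K_{i+1}\subseteq2K_i$, a frame of quality $Q_*$
for $K_i$ has quality $3Q_*$ for $K_{i+1}$. By this and Lemma~\ref{lem:descent}, every call to FR has
a valid input provided that the earlier calls were correct. There are $O(Q_*^2\ell)=\poly$ calls, and
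the output has the required accuracy. A level set with gap $\Delta$ contains a copy of $P$ scaled by
$2^{-O(\ell)}\Delta$, so all the bodies are admissible.

\emph{Bit lengths.} We fix the constants in the following order. The radii of the bodies determine
the bit lengths of their centers and of the levels $\tau$. These determine the bit lengths of the
vertices of $W$, and hence $\zeta$, $\zeta_1$ and $C_1$. Lemma~\ref{lem:inner} determines the value
of $\mu$ used in step 3 of FR, and hence the quality $Q'=\poly$ of the frames selected there. All
gaps in that step are at least $2^{-C_1\ell}/(4Q')^2$. This determines $\delta_0$, the precision in
step 2, and $C_2$. The output rows are scaled differences of the vectors $a/(\beta-\ip az)$. None of
these lengths depends on the bit length of $R_0$, so they do not grow from one call to the next.

\emph{One call to FR.} Suppose that the rounding in step 1 is correct. In normalized coordinates the
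vectors of step 2 have, before rounding, the distribution of Section~\ref{sec:shifted}. They are
generated as $S\omega$ and $n^{-4}(SS^T)^{-1}S\omega$ from independent standard Gaussian vectors
$\omega$. The coordinates of $\omega$ are drawn one at a time to $O(\ell)$ bits.

Assume the conclusion of Corollary~\ref{cor:finite}. By \eqref{eq:growth}, the first level set in step
3 lies between $\B$ and $\poly\cdot\B$. So $(0,R_0)$ is a frame of quality $\poly$ for it, and its
gap lies in $[2,2m\nu+2]$. The function $h$ can be evaluated to $O(\ell)$ bits in time $\poly$, and
the level sets met are admissible. By Lemmas~\ref{lem:round}--\ref{lem:descent} and \ref{lem:inner},
step 3 ends after $\poly$ descent steps, provided that its roundings are correct. We make their total
failure probability at most $1/4$. By Lemma~\ref{lem:final}, step 4 then succeeds. Each pass through
steps 2--4 thus succeeds with probability at least $1/2$.

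Moreover, by Lemma~\ref{lem:select}, \emph{any} frame returned in step 4 has quality $Q_*$, whatever
happened in steps 2 and 3. This is why a constant success probability per pass is enough, although
the number of calls depends on $Q_*$.

\emph{Time and memory.} Entries of $R_0$ and values of $h$ are computed directly from the oracle. The
matrix $S$ and the lists in step 3 refer to $R_0$. A rounding in step 3 refers to one frame selected
from such a list, and is discarded after the next selection. The depth of the implicit definitions is
therefore bounded by an absolute constant, and each pass takes time $\poly$. At any moment we store
two families of $mk$ vectors $u_i$, a bounded number of other vectors and selections, and the work
space of Lemmas~\ref{lem:round} and \ref{lem:select}. This is
$O(k\nu+\nu\log\nu)=O(\nu^{1+\gamma})$ bits.

\emph{Success probability.} Choose the failure probability in step 1 so that its sum over all calls
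is at most $1/4$. If the whole algorithm is stopped at suitable time and memory bounds of the stated
order, it succeeds with probability at least $1/2$. Run it $\ell$ times, and keep the best output that
the oracle confirms to lie in $P$.
\end{proof}

\subsection{Applications}\label{sec:examples}
Throughout this subsection $\gamma\in(0,\frac12]$ is fixed, and the algorithms succeed with
probability at least $1-2^{-\ell}$.

\begin{cor}[Piecewise linear functions]\label{cor:pl}
Let $\ell\ge\log_2n$, and let $\psi(x)=\max_i(\ip{a_i}x+\beta_i)$ have integer coefficients of
absolute value at most $2^\ell$. Suppose that an oracle returns an active pair $(a_i,\beta_i)$ at any
given point. Then $\psi$ can be minimized over $[-\rho,\rho]^n$, for an integer $1\le\rho\le2^\ell$,
to accuracy $2^{-\ell}$ within the bounds of Theorem~\ref{thm:LP}.
\end{cor}
\begin{proof}
The number $T=(n+1)4^\ell$ bounds $|\psi|$ on the box. Minimize $t$ over
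$$\{(x,t):\ x\in[-\rho,\rho]^n,\ \psi(x)\le t\le T+2\},$$
with the origin moved to $(0,T+1)$. This problem satisfies Assumption~\ref{ass} with $O(\ell)$ in
place of $\ell$.
\end{proof}

\begin{cor}[Submodular functions]
Let $\ell\ge\log_2n$. A submodular function on $n$ elements, with integer values of absolute value at
most $2^\ell$, can be minimized exactly from an evaluation oracle within the bounds of
Theorem~\ref{thm:LP}.
\end{cor}
\begin{proof}
The Lov\'asz extension is convex and piecewise linear with integer coefficients, and the greedy
algorithm finds an active piece \cite{GLS}. After rescaling the cube, Corollary~\ref{cor:pl}
minimizes it over $[0,1]^n$ to accuracy $1/2$. Its value at the point found is an average of the
values of the threshold sets of that point. By integrality, the best of these sets is optimal.
\end{proof}

Finally we return to problem \eqref{P}.

\begin{theorem}\label{thm:P}
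Let $X$ be a polytope with integer vertices, given by a linear oracle, and let $E$ be an integer
matrix. Let $g$ be $\sigma_g$-strongly convex with an $L_g$-Lipschitz gradient, and put
$\kappa=L_g/\sigma_g$. Suppose that $2^\ell$ bounds $n+r$, $L_g$, $1/\sigma_g$, $1/\epsilon$, and the
absolute values of the entries of $E$, $b$, $\nabla g(0)$ and the vertices. Then one can compute a
point within distance $\epsilon$ of some $x\in X$ with $f(x)\le\min_Xf+\epsilon$, using
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $O(\kappa\ell)$ evaluations of $\nabla g$, each to $O(\ell)$ bits;
\item $\kappa\,((n+r)\ell)^{O(1/\gamma)}$ linear-oracle calls and bit operations;
\item $O(((n+r)\ell)^{1+\gamma})$ bits of memory.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $M=2^{4\ell}$, and define
$$X'=\{(MEx,x):x\in X\},\qquad F(s,x)=g(s/M)+\ip bx+\frac{\sigma_g}{2M^2}\norm x^2 .$$
The polytope $X'$ has integer vertices with $O(\ell)$-bit coordinates, and one call to the oracle for
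$X$ minimizes a linear function over it. The last term of $F$ is at most $\epsilon$ on $X'$. Hence
the $x$-part of the minimizer of $F$ over $X'$ is $\epsilon$-optimal for \eqref{P}.

The function $F$ is smooth and strongly convex with condition number $\kappa$. So the projected
gradient map with stepsize $M^2/L_g$ is a contraction with factor $1-1/\kappa$. It therefore suffices
to perform $O(\kappa\ell)$ projected gradient steps, each with error at most
$\epsilon/(2\kappa)\ge2^{-O(\ell)}$.

It remains to project a short point $q$ onto $X'$. By the optimality conditions, the projection is
the minimizer of the $1$-strongly convex function
$$\chi(w)=\max_{v\in X'}\ip v{q-w}+\tfrac12\norm w^2 .$$
It lies in a box $[-\rho,\rho]^{n+r}$ with $\rho=2^{O(\ell)}$. Replace each $\frac12w_i^2$ by the
maximum of $tw_i-\frac12t^2$ over $t\in\eta\mathbb Z\cap[-\rho,\rho]$, where $\eta=2^{-O(\ell)}$. On
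the box, this changes $\chi$ by at most $(n+r)\eta^2/8$. After multiplication by a power of two, the
new function is piecewise linear with $O(\ell)$-bit integer coefficients, and one linear-oracle call
finds an active piece. Apply Corollary~\ref{cor:pl} with a large multiple of $\ell$ in place of
$\ell$. By strong convexity this gives the projection to the required accuracy, and the failure
probabilities of all the projections sum to at most $2^{-\ell}$.
\end{proof}

\appendix
\section{Rounding and Selection in Small Memory}
\noindent{\bf Linear algebra.} The determinant of an implicit $n\times n$ matrix $A$ can be computed
exactly in time $\poly$ with $O(n\ell)$ additional bits. Scale $A$ to be integral, so that $\det A$
has $O(n\ell)$ bits. For a prime $p>n$, compute
$\operatorname{tr}A^t=\sum_ie_i^TA^te_i$ modulo $p$ for $t=1,\dots,n$, using matrix-vector products.
Newton's identities then give $\det A$ modulo $p$. Combine the results for the first $O(n\ell)$ such
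primes by the Chinese remainder theorem, one prime at a time. Cramer's rule now gives any single
entry of $A^{-1}$. Faster methods are known \cite{LNY}, but we do not need them.

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Use the frame to choose coordinates in which $\B\subseteq K\subseteq\rho\B$, with an integer
$\rho=\poly$. The gauge $U$ of $K$ is then $1$-Lipschitz, and bisection evaluates it to any accuracy
$1/\poly$. Apply Lemma~\ref{lem:logconcave} to $U$ on $C=[-\rho,\rho]^n$. It gives
$\bar p+\frac1{10}\cE\subseteq5nK$ and $K\subseteq\bar p+2(n+2)\cE$. Consequently
\begin{equation}\label{eq:sandwich}
\frac{1}{50n}\cE\subseteq K-\frac{\bar p}{5n}\subseteq4(n+2)\cE,\qquad\Gamma\succeq(2n+4)^{-2}I .
\end{equation}
Suppose we have a list of points whose empirical mean $\hat p$ and covariance $\hat\Gamma$ are within
$n^{-6}$ of $\bar p$ and $\Gamma$ in every entry. Take $z=\hat p/(5n)$. Let the columns of $S$ be the
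centered points, scaled so that $SS^T=\hat\Gamma/(400n)^2$. By \eqref{eq:sandwich}, $(z,S)$ is a
rounding, with enough slack to return to the original coordinates and round all entries to short
numbers.

To produce the points we use the grid walk of Applegate and Kannan \cite{ApK}. Divide $C$ into cubes
of side $\eta=1/\poly$. Give each cube a computed weight within a factor $1\pm O(\eta\sqrt n)$ of the
values of $e^{-U}$ on it, and run the lazy Metropolis walk between adjacent cubes. For a log-concave
measure $\pi$ on a convex body of diameter $D$, every set $A$ has boundary measure at least
$\min\{\pi(A),1-\pi(A)\}/D$ \cite{LS}. Applied to unions of cubes, this shows that the walk has
conductance $\Omega(\eta/(\rho n^{3/2}))$. Its least stationary probability is $e^{-\poly}$. So after
$\poly$ steps it is within total variation distance $1/\poly$ of stationarity \cite{SJ}. Rounding the
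transition probabilities to $O(\ell)$ bits has a negligible effect. By Chebyshev's inequality, the
endpoints of $\poly$ independent walks estimate all first and second moments to any accuracy
$1/\poly$, with any failure probability $1/\poly$.

It remains to make this list implicit. Nisan's generator \cite{N} stretches a seed of $O(s\log T)$
bits to $T\le2^s$ bits, in polynomial time and in space proportional to the seed. No read-once
branching program with $s$ bits of state distinguishes its output from uniform with advantage greater
than $2^{-s}$. The event that one particular moment is estimated correctly is decided by such a
program with $s=O(n\ell)$: it keeps the current cube, counters, and one running sum. A union bound
over the $O(n^2)$ moments shows that the generator's output may be used in place of random bits. We
store the seed and $\hat p$, and recompute a column of $S$ by repeating the corresponding walk.
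\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:select}]
Ignore the zero members of $\cD$, and scale each remaining $d$ by a power of two so that
$\frac12<\norm{S^Td}\le1$. We use the barycentric spanner algorithm of \cite{AwK}. Choose $n$
linearly independent members greedily, using Gram determinants, and report failure if this is
impossible. Then, as long as possible, exchange one of them for a member that more than doubles the
absolute determinant. All entries are short, so there are $O(n\ell)$ exchanges. By Cramer's rule,
every member is now a combination of the rows of the resulting matrix $R$, with coefficients in
$[-2,2]$. Accept $R$ if $\operatorname{tr}\big((RSS^TR^T)^{-1}\big)\le\mu^2n^9$, and otherwise report
failure.

Pass to coordinates in which $SS^T=I$. Then $\B\subseteq K-z\subseteq n^3\B$ and
$\norm R\le\sqrt n$. An accepted matrix also has $\norm{R^{-1}}\le\mu n^5$, so $(z,R)$ is a frame of
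quality $\mu n^5$.

Suppose finally that $\cD$ is $\mu$-norming. Then it spans $\R^n$. If $\norm{Rv}\le1/(2\sqrt n)$,
every scaled member satisfies $|\ip dv|\le1\le w_K(d)$, and hence $\norm v\le2\mu n^3$. Thus
$\norm{R^{-1}}\le4\mu n^{7/2}$. The trace is then at most $16\mu^2n^8$, and $R$ is accepted.
\end{proof}

\end{document}
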